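# Singularities and K-theory of spherical orbit closures beyond the multiplicity-free case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the normalization of every Borel orbit closure in a spherical variety has rational singularities. This answers a question asked by Brion in 1999. We deduce a cancellation-free K-theoretic extension of Brion's cohomology formula, valid for every spherical subgroup. For the classical symmetric pairs of types A, B and C, we show that the orbit closures themselves are Du Bois, and we compute their K-classes. We also prove, over $\mathbb C$, the conjecture of Marberg and Pawlowski that symmetric Schubert determinantal ideals are prime.

## 1. Introduction

We work over $\mathbb C$. Let $G$ be a connected reductive group with Borel subgroup $B$ and Weyl group $W$, and put $\mathcal B=G/B$. Write $X^w$ for the Schubert variety of codimension $\ell(w)$, and $\mathcal O^w$ for the class of its structure sheaf.

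Let $H\subset G$ be spherical, meaning that it has finitely many orbits on $\mathcal B$. Brion [B1] showed that an $H$-orbit closure $Y$ has cohomology class
$$[Y]=\sum_w 2^{d(w)}[X^{w^{-1}}]. \tag{1.1}$$
The sum runs over the *Brion atoms* of $Y$, which Marberg [Ma] describes in all classical types. One calls $Y$ *multiplicity-free* if every $d(w)$ is zero.

### Previous results

- Multiplicity-free orbit closures have rational singularities [B1, B3], and their K-classes are known [Kn].
- Other orbit closures can be non-normal [BE, Pi]. Brion asked in the preprint version of [B1]: "is it true that the normalization of any $B$-orbit closure in a spherical variety has rational singularities?" Frobenius splitting methods treat certain orbit closures [HT, BS]. To my knowledge the question has remained open.
- For $H=O_n\subset GL_n$, the K-classes are represented by the orthogonal Grothendieck polynomials $\mathfrak G^O_z$, indexed by involutions $z$ [WY, MP1]. Formulas are known for vexillary $z$ [MP1, MW, MMY]. Even for those, describing the Schubert expansion is posed as an open problem in [MW].
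- Marberg and Pawlowski [MP2] conjectured that the natural minors generate the prime ideal of a symmetric matrix Schubert variety, and checked this for $n\le7$. The vexillary case is treated in [MMY].

### New results

**Theorem A.** *The normalization of any $B$-orbit closure in a spherical $G$-variety has rational singularities. In particular, so does the normalization of any $H$-orbit closure in $\mathcal B$.*

A *state* is a pair $x=(Q,L)$, where $Q$ is an $H$-orbit in $\mathcal B$ and $L$ is an equivariant rank one local system on $Q$. For a simple reflection $s$, let $\pi_s:\mathcal B\to G/P_s$ be the associated $\mathbb P^1$-bundle. Intersect $Q$ with a fibre that meets it. As in [LV], there are three cases.

- The intersection is finite, hence one or two points. We say that $s$ *raises* $x$. On the open orbit $Q'$ of $\pi_s^{-1}\pi_sQ$, the local system $\pi_s^*\pi_{s*}L$ is a sum of one or two rank one systems $L'$. The states $(Q',L')$ are the *$s$-successors* of $x$.
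- The intersection is open and $L$ is trivial on it. We say that $x$ is *$s$-flat*.
- The intersection is $\mathbb C^*$ and $L$ is nontrivial on it. We say that $x$ is *$s$-twisted*.

The splitting in the first case exists because closed subgroups of $B$ have abelian component groups.

Fix a reduced word $w=s_1\cdots s_k$. A *$w$-walk* is a sequence of states $x_0,\dots,x_k$ such that $x_k$ lies on the open orbit and, for each $i$, one of the following holds:

- $x_i$ is an $s_i$-successor of $x_{i-1}$;
- $x_i=x_{i-1}$, and this state is not $s_i$-flat.

**Theorem B.** *Let $Y=\overline Q$ be an $H$-orbit closure with normalization $\nu:\widetilde Y\to Y$. Let $n_w$ be the number of $w$-walks starting at $(Q,\mathbb C)$. Then*
$$[\nu_*\mathcal O_{\widetilde Y}]=\sum_{w\in W}(-1)^{\ell(w)-\operatorname{codim}Y}\,n_w\,\mathcal O^{w^{-1}}.$$

The terms of minimal length recover (1.1), and the signs are those predicted by [B2]. Vexillary $O_n$-orbit closures are normal, so Theorem B gives the expansion sought in [MW].

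For example, take $O_4\subset GL_4$ and $z=(2\,3)$. There are two $s_2$-successors, and one of them is twisted for $s_1$ and $s_3$. The class is
$$2\mathcal O^{s_2}-\mathcal O^{s_1s_2}-\mathcal O^{s_3s_2}+\mathcal O^{s_1s_3s_2}.$$

The next two theorems concern $Y$ itself, normal or not.

**Theorem C.** *For the pairs $(GL_n,O_n)$, $(SO_{2n+1},S(O_p\times O_q))$ and $(Sp_{2n},GL_n)$, every orbit closure $Y\subset\mathcal B$ is Du Bois, hence seminormal. The class $[\mathcal O_Y]$ is given by formula (6.1).*

These are the types AI, BI and CI. The types AII, AIII, CII and DIII are multiplicity-free, so DI is the only other classical type. In type DI we prove Theorem C only for the orbits satisfying condition $(\ast)$ of §4. The conclusion is false for $G_2$ (Remark 6.2).

Put $x\oplus y=x+y+\beta xy$ and $\partial_i^\beta f=\partial_i((1+\beta x_{i+1})f)$.

**Theorem D.**

1. *Let $w$ be a symmetric $n\times n$ partial permutation matrix, and let $r_{ij}$ be the rank of its upper left $i\times j$ block. The $(r_{ij}+1)$-minors of the upper left $i\times j$ blocks of a generic symmetric matrix generate a prime ideal.*

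2. *For every involution $z\in S_n$ we have $\mathfrak G^O_z=\Theta_1\Theta_2\cdots\Theta_n(1)$, where*
$$\Theta_t=\begin{cases}1& \text{if } z(t)=t,\\ \partial^\beta_{t-1}\partial^\beta_{t-2}\cdots\partial^\beta_{p_t}&\text{if } z(t)>t,\\ \prod_{j=k_t+1}^{t-1}(x_{k_t+1}\oplus x_j)&\text{if } z(t)<t.\end{cases}$$
*Here $p_t=\#\{a\le t:z(a)\ge z(t)\}$ and $k_t=\#\{a\le t:z(a)>t\}$.*

By [MP2], part 1 implies that orthogonal Grothendieck polynomials have stable limits. We do not address the Gröbner basis conjecture of [MP2].

## 2. Proofs of Theorems A and B

### Two vanishing lemmas

Let $D_s=\pi_s^*R\pi_{s*}$, acting on complexes on $\mathcal B$ or on any bundle with fibre $\mathcal B$. Bott–Samelson resolutions are rational. Hence any composite of the $D_s$ is the integral transform whose kernel is the structure sheaf of a $G$-orbit closure in $\mathcal B\times\mathcal B$.

Call a complex *admissible* if every such composite, including the empty one, sends it into $D^{\le0}$.

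**Lemma 2.1.** *If $\mathcal F$ is admissible and $\mathcal N$ is a globally generated homogeneous line bundle on $\mathcal B$, then $\mathcal F\otimes\mathcal N$ is admissible.*

*Proof.* By Mathieu's theorem [Mat], the restriction of $\mathcal N$ to a Schubert variety has a $B$-equivariant filtration whose quotients are structure sheaves of Schubert varieties, twisted by characters. Apply this to the kernel. Each transform of $\mathcal F\otimes\mathcal N$ becomes an iterated extension of transforms of $\mathcal F$, twisted by line bundles. ∎

**Lemma 2.2.** *Let $\Omega$ be a smooth projective $G$-variety with a dense orbit. If $\mathcal N$ is a globally generated $G$-linearized line bundle, then $H^j(\Omega,\mathcal N)^G=0$ for $j>0$.*

*Proof.* We use Teleman's quantization argument [Te, HL]. The total space $T$ of $\mathcal N^{-1}$ is smooth and is projective over an affine variety. It suffices to show that $H^j(T,\mathcal O)^G=0$ for $j>0$.

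Take the Kempf–Ness stratification of $T$ for an ample linearization. Each stratum has the form $S=G\times^PS^+$, where $P$ is the parabolic subgroup of a cocharacter $\lambda$. (For the semistable stratum, $\lambda$ is trivial.) Here $S^+$ is the attracting affine bundle over an open subset $S^0$ of $T^\lambda$, and $S^0$ has a good quotient by the centralizer $G_\lambda$.

The $\lambda$-weights of functions on $S^+$ are nonpositive. The $\lambda$-weights of $(\operatorname{Lie}R_uP)^*$, and of the normal bundle $N_S$ along $S^0$, are negative. Local cohomology along $S$ is filtered by the bundles $\operatorname{Sym}^kN_S\otimes\det N_S$. So strata of positive codimension contribute no invariants. For the open stratum, taking weight zero gives
$$R\Gamma(T,\mathcal O)^G=R\Gamma(S^0,\mathcal O)^{G_\lambda}=R\Gamma(S^0/\!/G_\lambda,\mathcal O).$$
The group $G\times\mathbb C^*$ has a dense orbit on $T$, so $\mathbb C^*$ has a dense orbit on the normal variety $S^0/\!/G_\lambda$. This variety is therefore a point or a smooth rational curve, and its structure sheaf has no higher cohomology. ∎

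### The complexes $\Phi$

By Sumihiro's theorem, it suffices to prove Theorem A for a $G$-stable closed subvariety $X$ of a projective space having finitely many $B$-orbits. We do not assume that $X$ is normal. The $B$-orbit closures $Y\subset X$ correspond to the $G$-orbit closures $G\times^BY\subset\mathcal B\times X$. Define states and the three cases for $G$-orbits in $\mathcal B\times X$ exactly as in §1.

Let $Q$ be a smooth locally closed subvariety of a projective variety, and let $L$ be a local system on $Q$ with finite monodromy. Choose a finite Galois cover of $Q$ trivializing $L$. Let $\Gamma$ be its group and $L_0$ the corresponding representation. Choose a $\Gamma$-equivariant smooth projective compactification $\Omega$ of the cover, with a morphism $\rho$ to the ambient variety. Put
$$\Phi(Q,L)=(R\rho_*\mathcal O_\Omega\otimes L_0)^\Gamma.$$

Quotient singularities are rational. So $\Phi(Q,L)$ is independent of the choices, and is unchanged when $Q$ is replaced by a dense open subset. It is additive in $L$ and commutes with pullback along $\mathbb P^1$-bundles.

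For a state, write $Q=G/G_y$. We can use the cover $G/G_y^\circ$ and take $\Omega$ to be $G$-equivariant. Then $\Omega$ has a dense $G$-orbit.

**Proposition 2.3.** *Let $x$ be a state.*

- *If $s$ raises $x$, then $D_s\Phi(x)=\bigoplus\Phi(x')$, summed over the $s$-successors $x'$.*
- *If $x$ is $s$-flat, then $\Phi(x)$ is a pullback along $\pi_s$, so $D_s\Phi(x)=\Phi(x)$.*
- *If $x$ is $s$-twisted, then $D_s\Phi(x)=0$.*

*Proof.* In the first case $Q\to\pi_sQ$ is finite étale. Frobenius reciprocity gives $R\pi_{s*}\Phi(Q,L)=\Phi(\pi_sQ,\pi_{s*}L)$, and we pull back. In the second case $L$ descends to $\pi_sQ$.

In the third case, put $g=\pi_s\rho$. A general fibre of $g$ is a disjoint union of compactified covers of $\mathbb C^*$, hence of projective lines. Since $H^0(\mathbb C^*,L)=0$, the complex $(Rg_*\mathcal O_\Omega\otimes L_0)^\Gamma$ vanishes generically on $g(\Omega)$. So does its Grothendieck dual. The cohomology sheaves of the dual are summands of the sheaves $R^ig_*\omega_\Omega$, which are torsion-free on $g(\Omega)$ by Kollár's theorem [Ko]. Hence the complex is zero. ∎

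### Proof of Theorem A

We show that every $\Phi(x)$ is a sheaf in degree zero. For trivial $L$ this is Theorem A. Following Seshadri and Brion, we use descending induction on $\dim Q$.

Let $\mathcal H^j$ be the cohomology sheaves of $\Phi(x)$. If $x$ is $s$-flat, they are pullbacks along $\pi_s$. Otherwise $R\pi_{s*}\Phi(x)$ is a sheaf, by Proposition 2.3 and induction. The fibres of $\pi_s$ are curves, so the spectral sequence with terms $R^i\pi_{s*}\mathcal H^j$ degenerates. Thus in the non-flat cases
$$R\pi_{s*}\mathcal H^j=0\quad(j\ge1),\qquad D_s\mathcal H^0=D_s\Phi(x). \tag{2.1}$$
It follows that every composite of the $D_s$ sends $\mathcal H^0$ to a sum of copies of $\mathcal H^0$ and of sheaves $\Phi(x')$ on larger orbits.

Let $p:\mathcal B\times X\to\mathcal B$ be the projection. Choose $m$ so large that, after twisting by $\mathcal O_X(m)$, all the finitely many sheaves $\mathcal H^j$ and $\Phi(x')$ are $p$-acyclic and relatively generated. Put $\mathcal E^j=p_*\mathcal H^j(m)$. These are homogeneous vector bundles on $\mathcal B$, and $\mathcal E^0$ is admissible.

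Suppose that $j\ge1$ is minimal with $\mathcal H^j\ne0$. Then $\mathcal E^j\neq0$, so it has a homogeneous line subbundle $\mathcal N^{-1}$ by the Lie–Kolchin theorem. On a fibre of $\pi_s$, the bundle $\mathcal E^j$ is trivial if $x$ is $s$-flat, and otherwise has no sections by (2.1). So $\mathcal N$ has nonnegative degree on all these fibres, and is globally generated.

By Lemma 2.1, $H^{j+1}(\mathcal B,\mathcal E^0\otimes\mathcal N)=0$. Therefore the nonzero invariant section of $\mathcal E^j\otimes\mathcal N$ survives in the Leray spectral sequence, and
$$H^j\big(\mathcal B\times X,\ \Phi(x)\otimes(\mathcal N\boxtimes\mathcal O_X(m))\big)^G\ne0.$$
This group is a summand of $H^j(\Omega,\rho^*(\mathcal N\boxtimes\mathcal O_X(m)))^G$, which is zero by Lemma 2.2. This is a contradiction.

For the statement about $H$-orbits, let $X$ be a completion of $G/H$ and restrict to $\mathcal B\times\{eH\}$. ∎

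### Proof of Theorem B

After the same restriction, Proposition 2.3 holds for states on $\mathcal B$, and $\Phi(Q,\mathbb C)=\nu_*\mathcal O_{\widetilde Y}$.

The class $(D_s-1)\mathcal O^u$ equals $\mathcal O^{us}-\mathcal O^u$ if $us<u$, and is zero otherwise. By induction on $k$, the coefficient of $\mathcal O^{w^{-1}}$ in any class $\xi$ is therefore
$$\operatorname{rank}\big((D_{s_k}-1)\cdots(D_{s_1}-1)\xi\big).$$
Expand this for $\xi=[\Phi(Q,\mathbb C)]$ using Proposition 2.3. Flat states are killed, a move to a successor has sign $+1$, and a stationary step has sign $-1$. The rank of $\Phi(x)$ is $1$ on the open orbit and $0$ otherwise. Every walk has exactly $\operatorname{codim}Y$ nonstationary steps, so all walks have the stated sign. ∎

## 3. Log canonical families of quadratic forms

For Theorems C and D we construct a Du Bois complete intersection $Z$ and a proper map $\mu:Z\to Y$ with $R\mu_*\mathcal O_Z=\mathcal O_Y$. This section provides the Du Bois property.

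A *$d$-scheme* is a scheme $S$ of finite type that is locally cut out by $c$ equations in a smooth variety $A$ of dimension $d+c$. Let $\Delta=\sum e_k(g_k)$ be a formal sum, with $g_k$ sections of line bundles and $e_k\in\mathbb Q_{\ge0}$. Call $(S,\Delta)$ *lc* if, for all $m\ge1$ and all $0\le p_k\le m$,
$$\dim\{\gamma\in S(\mathbb C[t]/t^m):\operatorname{ord}_\gamma g_k\ge p_k\text{ for all }k\}\le md-\sum e_kp_k. \tag{3.1}$$

**Lemma 3.1.** *Let $I$ be the ideal of $S$ in $A$, and lift the $g_k$ arbitrarily to $A$. Then $(S,\Delta)$ is lc if and only if $(A,I^c\prod g_k^{e_k})$ is log canonical near $S$.*

*Proof.* We follow the method of [EMY]. By the jet criterion proved there, log canonicity means the following. For all $m\ge1$ and $p_k\ge0$, the arcs with $\operatorname{ord}I\ge m$ and $\operatorname{ord}g_k\ge p_k$ have codimension at least $cm+\sum e_kp_k$. When $m\ge\max p_k$, this is (3.1).

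Suppose instead that $m<m'=\max p_k$, and work modulo $t^{m'}$. Each component of the contact locus is closed and stable under rescaling $t$. So it contains a constant jet on $S$. Imposing $\operatorname{ord}I\ge m'$ therefore leaves it nonempty, and raises its codimension by at most $c(m'-m)$. Thus the inequality for $m'$ implies the inequality for $m$. ∎

**Lemma 3.2.**

(a) *If $(S,\Delta)$ is lc, then $S$ is a reduced Du Bois local complete intersection of pure dimension $d$. No $g_k$ with $e_k>0$ vanishes on a component of $S$.*

(b) *The lc property is preserved by lowering coefficients, and by exchanging $(gg')$ with $(g)+(g')$.*

(c) *It is preserved by smooth pullback, even after adding a relative normal crossing divisor with coefficient $1$. It descends along smooth surjections.*

(d) *If $(S,\Delta+(g))$ is lc, then so is $(\{g=0\},\Delta)$, where $\{g=0\}$ is regarded as a $(d-1)$-scheme.*

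(e) *Let $h:N'\to N$ be a birational morphism of smooth varieties, with effective divisors satisfying $K_{N'}+D'=h^*(K_N+D)$. Let $S\to N$ be a morphism. If $(S,\Delta+D)$ is lc, then so is $(S\times_NN',\Delta+D')$, with the same $d$.*

(f) *Let $g$ be a fibrewise quadratic form on a $\mathbb P^1$-bundle $P\to S$, with discriminant $\delta$. If $(S,\Delta+\frac12(\delta))$ is lc, then so is $(P,\Delta+(g))$.*

*Proof.* (a) Taking $m=1$ in (3.1) gives the dimension and the last assertion. Taking $m=2$ gives generic smoothness, so $S$ is reduced. Its components are log canonical centres of $(A,I^c)$, and unions of log canonical centres are Du Bois [KK, Theorem 1.4].

Part (b) follows from Lemma 3.1. Parts (c) and (d) follow directly from (3.1).

(e) Embed $S$ in $A\times N$ by its graph. Then pull the ambient pair back to $A\times N'$ and apply Lemma 3.1.

(f) Lift the coefficients of $g$ to $A$. Log canonicity of the ambient pair means that $(|I|^c\prod|g_k|^{e_k})^{-2\sigma}$ is locally integrable for all $0<\sigma<1$. On a fibre, write $g=a\,l_1l_2$ with linear forms $l_i$ of norm $1$. On unit vectors we have $|\det(l_1,l_2)|\le|l_1|+|l_2|$, and hence
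$$|g|\ge\tfrac12|\delta|^{1/2}\min(|l_1|,|l_2|).$$
So $\int_{\mathbb P^1}|g|^{-2\sigma}\le C_\sigma|\delta|^{-\sigma}$, which proves (f). ∎

Let $V$ be a rank $v$ bundle on $S$ with a symmetric form $q$. On the flag bundle $\mathrm{Fl}(V)$, let $\delta_k$ be the determinant of $q$ on the $k$-dimensional subspace, with $\delta_0=1$. Call $(S,V)$ *tame* if
$$\Big(\mathrm{Fl}(V),\ \tfrac12\sum_{k=1}^v(\delta_k)\Big)$$
is lc. Call it *weakly tame* if this holds with $\delta_v$ omitted.

As a function of the $k$-th subspace, $\delta_k$ is a binary quadratic form. By Sylvester's identity, its discriminant is a nonzero scalar multiple of $\delta_{k-1}\delta_{k+1}$. So Lemma 3.2(b), (c) and (f) allow the following move on an lc boundary $\sum e_j(\delta_j)$:
$$(e_{k-1},0,e_{k+1})\longmapsto(e_{k-1}-\tfrac12,\,1,\,e_{k+1}-\tfrac12),\qquad\text{provided } e_{k\pm1}\ge\tfrac12. \tag{3.2}$$
There is no condition on $e_0$.

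It is convenient to write $e_k=\frac12-u_k+u_{k+1}$, with $u\in\{0,\frac12\}^v$ and $u_{v+1}=0$. Then (3.2) replaces consecutive entries $(\frac12,0)$ of $u$ by $(0,\frac12)$. Tameness is the case $u=0$.

**Proposition 3.3.** *Suppose that $(S,V)$ is tame. Then each of the following pairs $(S',V')$ is tame.*

1. *$S'$ parametrizes hyperplanes $V'\subset V$.*
2. *$S'=\operatorname{Hom}(\mathbb C^v,V)$, and $V'=\mathbb C^v$ carries the pulled-back form.*
3. *$S'$ is the $(d+v-2)$-scheme of pairs $\ell\subset U\subset V$ of a line and a hyperplane with $q(\ell,U)=0$, and $V'=U/\ell$.*

*In case 3, every component of $S'$ dominates a component of $S$. In case 1 it suffices to assume weak tameness. Operation 2 also preserves weak tameness.*

*Proof.* Case 1 is immediate, since $\mathrm{Fl}(V')=\mathrm{Fl}(V)$.

*Case 2.* Trivialize $V$ and lift $q$ to $A$. By $GL_v$-symmetry we may fix the standard flag in $V'$. Consider the proper birational map
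$$\{(\varphi,F_\bullet):\varphi(\mathbb C^k)\subset F_k\text{ for all }k\}\longrightarrow\operatorname{Hom}(\mathbb C^v,V).$$
Its source is a bundle of triangular matrices over $\mathrm{Fl}(V)$. Let $t_1,\dots,t_v$ be the diagonal entries. The Jacobian is $\prod t_i^{v-i}$, and $\delta'_k=(t_1\cdots t_k)^2\delta_k$.

So the crepant pullback of $\frac12\sum(\delta'_k)$ is $\frac12\sum(\delta_k)+\sum(t_i)$. This is lc by Lemma 3.2(c). If $\delta'_v$ is omitted, the crepant pullback is just $\frac12\sum_{k<v}(\delta_k)$.

*Case 3.* Lower $e_1$ to $0$ and apply (3.2) for $k=1,\dots,v-1$. This shows that $(\delta_{v-1})+\frac12\sum_{k\le v-2}(\delta_k)$ is an lc boundary.

Locally, the Gram matrix of the hyperplane $U$ in an adapted basis maps $\mathrm{Fl}(V)$ to the space $N$ of symmetric matrices of size $v-1$. Consider the birational morphism to $N$ given by
$$h(C,w,y)=\begin{pmatrix}C&-Cw\\-w^TC&y+w^TCw\end{pmatrix},$$
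where $C$ is symmetric of size $v-2$. Its Jacobian is $\pm\det C$, and $h^*\det=y\det C$. By Lemma 3.2(e) and (d), the locus $y=0$ in the fibre product is lc with boundary $\frac12\sum_{k\le v-2}(\delta_k)$.

This locus parametrizes a point $(\ell,U)\in S'$, with $\ell=\langle(w,1)\rangle$, together with a flagged complement to $\ell$ in $U$. It maps smoothly onto $\mathrm{Fl}(V')$, and $\delta'_k$ pulls back to $\delta_k$. So $(S',V')$ is tame.

It remains to prove dominance. The form on $V'$ is generically nondegenerate, so $V$ has corank at most $2$ at the generic points of $S'$. The fibres of $S'\to S$ have dimension $v-2$ in coranks $0$ and $1$, and dimension $v-1$ in corank $2$.

The corank $1$ locus has codimension at least $1$ in $S$. Jets centred over the corank $2$ locus satisfy $\operatorname{ord}\delta_v\ge2$ and $\operatorname{ord}\delta_{v-1}\ge1$. So (3.1) with $m=2$ shows that this locus has codimension at least $3/2$, hence at least $2$. Thus every component of $S'$ meets the part over corank $0$, where $S'\to S$ is smooth. ∎

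## 4. A complete intersection model

### Orbits

In type AI, let $E=F_n=\mathbb C^n$ carry a nondegenerate symmetric form $q$.

In types BI, CI and DI, let $E=E_+\oplus E_-$ carry the defining form $\langle\,,\rangle$ of $G$. The summands are mutually orthogonal in types BI and DI, and Lagrangian in type CI. Let $\theta$ act by $\pm1$ on $E_\pm$, and put $q(x,y)=\langle x,\theta y\rangle$. This form is symmetric. The variety $\mathcal B$ consists of the isotropic flags $F_1\subset\dots\subset F_n$. In type DI we use both components and the group $O_p\times O_q$, which just replaces each orbit closure by two disjoint copies.

Orbits are indexed by involutions in type AI, and by symmetric or skew-symmetric clans otherwise [MO; Ma, §2]. We sort the positions $1,\dots,n$ as follows.

- A position is *radical* if it carries a sign, or lies on an arc contained in the first half of the clan.
- A position is *fixed* if it is joined to its mirror image.
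- If $a<b$ and $a$ is joined to the mirror image of $b$, then $(a,b)$ is a *pair*, with *opener* $a$ and *closer* $b$.

In type AI, the fixed positions and pairs are the fixed points and 2-cycles of the involution.

Let $r_i$ be the number of radical positions that are at most $i$. For any flag, the radical $R$ of $q|_{F_n}$ has the form $R_+\oplus R_-$ with $R_\pm\subset E_\pm$. (In type AI it is zero.) The orbit is characterized by three conditions:

1. $\dim(F_i\cap R)=r_i$ for all $i$.
2. The flag induced on $R$ lies in the $GL(R_+)\times GL(R_-)$-orbit given by the clan on the radical positions.
3. For $i\le j$, the kernel of $q:F_i\to F_j^*$ has dimension $r_i+\#\{\text{pairs }(a,b):a\le i,\ b>j\}$.

Fix an orbit, with closure $Y$. In type DI only, we assume:

$(\ast)$ *Every closer has a fixed position somewhere to its right.*

### The model

Let $Z_n$ be the smooth projective scheme parametrizing:

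- an isotropic subspace $R=R_+\oplus R_-$ with the prescribed dimensions;
- a point of an equivariant resolution of the closure of the orbit in condition 2;
- a maximal isotropic subspace $F_n\supset R$.

Index the resulting flag in $R$ so that $\dim R_i=r_i$. In type AI, let $Z_n$ be a point.

Let $M\to Z_n$ parametrize the flags $F_\bullet$ in $F_n$ with $R_i\subset F_i$ for all $i$. It is a tower of projective bundles. Let $f:M\to\mathcal B$ be the natural map.

Number the pairs $(a_s,b_s)$ so that $b_1>b_2>\cdots$, and put $b_0=n+1$ and $N_i^0=R_i$. Let $Z\to M$ be the scheme of subspaces $N_i^s\subset F_i$, for $s\ge1$ and $i<b_s$, satisfying
$$N_i^{s-1}\subset N_i^s,\qquad N_{i-1}^s\subset N_i^s,\qquad q(N^s_{b_s-1},F_{b_s-1})=0.$$
Here $N_i^s/N_i^{s-1}$ is required to be a line if $i\ge a_s$, and zero otherwise. Let $\mu:Z\to\mathcal B$ be the natural map.

Put $N_t=N_t^s$ for the largest $s$ with $b_s>t$. Put $k_t=\dim N_t$ and $V_t=F_t/N_t$. The form $q$ descends to $V_t$.

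Let $Z^\circ\subset Z$ be the open set on which:

- $R_\bullet$ lies in the orbit of condition 2;
- every $V_t$ is nondegenerate;
- every map $F_{i-1}/N^s_{i-1}\to F_i/N^s_i$ is injective.

**Proposition 4.1.** *The scheme $Z$ is a reduced Du Bois local complete intersection. The subset $Z^\circ$ is dense, and $\mu(Z)=Y$.*

*Proof.* Let $Z_t\to Z_n$ parametrize the data with indices $i\ge t$, so that $Z_0=Z$. We show by descending induction that $(Z_t,V_t)$ is tame. In type DI we get only weak tameness until a fixed position has been passed.

*The case $t=n$.* The scheme $\mathrm{Fl}(V_n)$ is an étale locally trivial bundle whose fibre is the flag variety of $E'=R^\perp/R$. So it suffices to work on this fibre, where every $\delta_k$ is nonzero.

Choose a point at which no $\delta_k$ vanishes, and degenerate by a regular cocharacter for which it is the extremal fixed point. Then $\delta_k$ degenerates to the square of the $k$-th extremal Plücker coordinate. Hence $\frac12\sum_{k<v}(\delta_k)$ degenerates to a sum of distinct Schubert divisors. In types AI and CI the same holds for $\frac12\sum_{k\le v}(\delta_k)$.

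The sum of all Schubert divisors is a log canonical boundary [KS], and log canonicity is open in smooth proper families. This proves weak tameness in all types, and tameness in types AI and CI.

In type BI, we may assume that $\dim E'_-=v$. On isotropic subspaces, $q(x,y)=-2\langle x_-,y_-\rangle$. So, up to a scalar, $\delta_v=g^2$ with $g=\det(V_n\to E'_-)$.

Fix the subspace $U$ of dimension $v-1$, so that $V_n$ varies in a conic. The section $g$ is given by pairing with the cross product of the projections to $E'_-$ of a basis of $U$. Its discriminant on the conic is the squared length of that vector, which is a nonzero scalar multiple of $\delta_{v-1}$. Thus Lemma 3.2(f) lets us change $u_v$ from $\frac12$ to $0$. Weak tameness is the case $u=(\frac12,\dots,\frac12)$. Alternating this new move with (3.2), we reach $u=0$.

*The step from $t$ to $t-1$.* If $t$ is fixed, then $Z_{t-1}\to Z_t$ is operation 1 of Proposition 3.3. If $t$ is a closer, it is operation 3. In type DI, condition $(\ast)$ ensures that tameness is reached before any closer.

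Otherwise, put $s_0=0$ if $t$ is radical, and define $s_0$ by $t=a_{s_0}$ if $t$ is an opener. Put
$$p_t=\dim N_t^{s_0}.$$
The spaces $N^s_{t-1}$ with $s\le s_0$ are forced. For $s>s_0$ we successively choose a hyperplane $N^s_{t-1}\subset N^s_t$ containing $N^{s-1}_{t-1}$. Each such choice is a point or a $\mathbb P^1$. Finally we choose a hyperplane $F_{t-1}\subset F_t$ containing $N_{t-1}$.

So $Z_{t-1}\to Z_t$ is a tower of projective bundles. The frames of $V_{t-1}$ form an open subset of $\operatorname{Hom}(\mathbb C^v,F_t/N_{t-1})$, where $v=\operatorname{rank}V_t$. This bundle maps smoothly to $\operatorname{Hom}(\mathbb C^v,V_t)$. Operation 2 and Lemma 3.2(c) complete the induction.

The first assertion now follows from Lemma 3.2(a). At each step, every component dominates a component, and a general choice preserves the conditions defining $Z^\circ$. So $Z^\circ$ is dense. Conditions 1–3 hold on $Z^\circ$, and therefore $\mu(Z)=Y$. ∎

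## 5. Cohomology of the model

### Removing one chain of lines

The following argument adapts the Kempf–Lascoux–Weyman method [We].

Let $\mathcal C$ be the stack of chains $F_1\to\dots\to F_h$ of given dimensions, with a symmetric form $q$ on $F_h$. The maps need not be injective. Thus $\mathcal C$ is the quotient of a vector space by $\prod GL(F_i)$. A *tensor bundle* is the bundle associated with a polynomial representation of this group.

Fix $a$ such that $F_i\neq0$ for $i\ge a$. Let $\alpha:\mathcal Q\to\mathcal C$ parametrize lines $\ell_i\subset F_i$, for $a\le i\le h$, such that $\ell_i$ maps into $\ell_{i+1}$ and $q(\ell_h,F_h)=0$. Put $\ell_i=0$ for $i<a$. Passing to the quotient chain $F_\bullet/\ell_\bullet$ is a smooth morphism from $\mathcal Q$ to a stack of the same kind as $\mathcal C$.

**Lemma 5.1.** *Let $P$ be a tensor bundle. The cone of $P(F_\bullet)\to R\alpha_*P(F_\bullet/\ell_\bullet)$ is an iterated extension of objects*
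$$\det F_i\otimes P'[1]\quad(a\le i\le h)\qquad\text{and}\qquad P'[k]\quad(k\ge2),$$
*where each $P'$ is a tensor bundle.*

*Proof.* Let $\mathcal Q_i$ parametrize compatible lines $\ell_a,\dots,\ell_i$, with no condition on $q$. Thus $\mathcal Q_{a-1}=\mathcal C$. Consider objects on $\mathcal Q_i$ of the form
$$\ell_a^{m_a}\otimes\dots\otimes\ell_i^{m_i}\otimes P'[k],\qquad m_j\ge0,\qquad m=\sum m_j.$$
Call such an object *allowed* if $k\ge\max(1,m)$ and if, when $(k,m)=(1,0)$, the bundle $P'$ has a factor $\det F_j$ with $j\ge a$.

On $\mathcal Q_h$, resolve $\mathcal O_{\mathcal Q}$ by the Koszul complex of $\ell_h\otimes F_h$. Resolve $P(F_\bullet/\ell_\bullet)$ by the Schur complex $P(\ell_\bullet\to F_\bullet)$. The tensor product of these complexes has $P(F_\bullet)$ in degree zero, and all its other terms are allowed.

It remains to show that pushforward along $b:\mathcal Q_i\to\mathcal Q_{i-1}$ fixes $\mathcal O$ and sends allowed objects to extensions of allowed objects. Put $d=\dim F_i$.

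For $i>a$, the map $b$ is the blow-up of the zero locus of the regular section $\ell_{i-1}\to F_i$. So $Rb_*\mathcal O=\mathcal O$. The exceptional divisor $\mathcal E$ is the bundle $\mathbb P(F_i)$ over this zero locus. The line bundle $\ell_i^{m_i}$ is filtered by $\ell_{i-1}^{m_i}$ and the sheaves $\ell_{i-1}^{m_i-j}\otimes\ell_i^j|_{\mathcal E}$ for $1\le j\le m_i$.

The first piece leaves $k$, $m$ and $P'$ unchanged. The pieces with $j<d$ push forward to zero. For $j\ge d$, the only cohomology is
$$H^{d-1}(\mathbb P(F_i),\ell_i^j)=\det F_i\otimes\operatorname{Sym}^{j-d}F_i.$$
Resolve the zero locus by its Koszul complex. The resulting terms are
$$\ell_{i-1}^{m_i-j+p}\otimes\Lambda^{d-p}F_i\otimes\operatorname{Sym}^{j-d}F_i\,[p-d+1],\qquad0\le p\le d.$$
The new invariants are $k'=k+p-d+1$ and $m'=m-j+p$. Since $k\ge m\ge j\ge d$, we have $k'\ge m'+1$. Moreover, $k'=1$ forces $p=0$, which gives a factor $\det F_i$. So these terms are allowed.

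For $i=a$, the map $b$ is a projective bundle. Objects with $m_a=0$ are unchanged. For the others, the same calculation applies with $j=m_a$ and $p=0$. ∎

Let $\mathcal C_s$ be the stack of chains having the dimensions of $(F_i/N_i^s)_{i<b_s}$. We pass from $\mathcal C_{s-1}$ to $\mathcal C_s$ in three steps: truncate the chain at $b_s-1$, choose lines as above with $a=a_s$, and take the quotient. By definition, $Z$ is the iterated fibre product of these correspondences with $M\to\mathcal C_0$.

At points of $Z^\circ$, the map $M\to\mathcal C_0$ is smooth. So are the truncations, because restricting a form to a subspace is smooth. Hence the fibre product is transverse along $Z^\circ$. Since $Z^\circ$ is dense, $Z$ has the expected dimension. All the stacks involved are smooth, so the fibre product is Tor-independent.

Base change therefore identifies $Rg_*\mathcal O_Z$, for $g:Z\to M$, with the pullback of a complex $\mathcal K$ on $\mathcal C_0$. This complex is obtained from $\mathcal O$ by pulling and pushing through the correspondences. Applying Lemma 5.1 repeatedly gives the following.

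**Corollary 5.2.** *The cone of $\mathcal O\to\mathcal K$ is an iterated extension of objects $P[k]$, with $P$ a tensor bundle and $k\ge1$. Those with $k=1$ have the form*
$$P=\Lambda^{d}F_i\otimes P'(F_1,\dots,F_{b_s-1}),\qquad a_s\le i<b_s.$$
*Here $F_\bullet$ denotes the universal chain on $\mathcal C_0$, and $d=i-\dim N_i^{s-1}$.*

### The radical positions

In type AI we have $M=\mathcal B$, and the next proposition is trivial.

**Proposition 5.3.**

1. *$R^jf_*P=0$ for $j>0$ and every tensor bundle $P$ in the quotients $F_i/R_i$.*
2. *The map $\mathcal O_{\mathcal B}\to f_*\mathcal O_M$ is surjective.*

*Proof.* (1) We may assume that $P=\bigotimes_tP_t(F_t/R_t)$, with each $P_t$ a Schur functor. Let $M_t$ parametrize a point of $Z_n$, subspaces $F_t\subset\dots\subset F_n$ with $R_i\subset F_i$, and a complete flag in $F_t/R_t$. Together with the flag in $R_t$, these data define a map $M_t\to\mathcal B$.

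Let $\mathcal F_t$ be the derived direct image of $\bigotimes_{i>t}P_i$ under this map. Then $\mathcal F_0=Rf_*P$, and
$$\mathcal F_{t-1}=\begin{cases}D_{t-1}\cdots D_{r_t}\big(\mathcal F_t\otimes P_t(F_t/F_{r_t})\big)&\text{if $t$ is radical},\\ \mathcal F_t\otimes P_t(F_t/F_{r_t})&\text{otherwise}.\end{cases}$$
We claim that $\mathcal F_t$ is admissible for the functors $D_1,\dots,D_{t-1}$.

The scheme $M_n$ is a resolution of an orbit closure $Y_0$. Its clan is obtained by moving the radical positions to the front and making all other positions fixed. So $\mathcal F_n$ is admissible, by Proposition 2.3 and the proof of Theorem A.

The complex $\mathcal F_t$ is pulled back along the map that forgets the flag in $F_t/F_{r_t}$. By the Borel–Weil theorem, $P_t(F_t/F_{r_t})$ is the direct image under this map of a line bundle that is globally generated along $\mathrm{Fl}(F_t)$. Lemma 2.1 for $GL_t$ now gives the inductive step. Hence $\mathcal F_0\in D^{\le0}$.

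(2) Define $f':M'\to\mathrm{Fl}(1,\dots,n;E)$ like $f$, but without any isotropy conditions. It is a resolution of a $GL(E_+)\times GL(E_-)$-orbit closure. Such closures are multiplicity-free, so they have rational singularities [B1].

Apply this also to the larger spaces $E_\pm\oplus W_\pm$, and restrict to flags that project injectively to $E$. The flag variety becomes the vector bundle $\operatorname{Hom}(F_n,W_+\oplus W_-)$. The resolution becomes the vector bundle
$$\operatorname{Hom}(F_n/R_-,W_+)\oplus\operatorname{Hom}(F_n/R_+,W_-)$$
over $M'$. Take multilinear weight spaces for $W_\pm$ in the rings of functions. We find that
$$T_{a,b}=(F_n/R_+)^{\otimes a}\otimes(F_n/R_-)^{\otimes b}$$
is $f'$-acyclic, and that $F_n^{\otimes(a+b)}\to f'_*T_{a,b}$ is surjective.

Now resolve each $R_\pm$ by the complex $F_n\to F_n/R_\pm$. These two facts give
$$R^kf'_*(R_+^{\otimes a}\otimes R_-^{\otimes b})=0\qquad\text{for }k\ge\max(a+b,1). \tag{5.1}$$

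The subscheme $M\subset M'$ is the zero locus of $\langle\,,\rangle|_{F_n}$, regarded as a section of $(\mathcal U/\mathcal V)^*$. Here
$$(\mathcal U,\mathcal V)=\begin{cases}(\operatorname{Sym}^2F_n,\ R_+\otimes R_-)&\text{in types BI and DI},\\(\Lambda^2F_n,\ \Lambda^2R_+\oplus\Lambda^2R_-)&\text{in type CI}.\end{cases}$$
This section is transverse. To see this, first impose that $R$ is isotropic and then that $F_n$ is. Both steps are transverse because the form is nondegenerate.

The bundle $\Lambda^k(\mathcal U/\mathcal V)$ has a left resolution with $j$-th term $\operatorname{Sym}^j\mathcal V\otimes\Lambda^{k-j}\mathcal U$, for $0\le j\le k$. The bundle $\mathcal U$ is a pullback along $f'$, and $k+j\ge2j$. So (5.1) gives $R^kf'_*\Lambda^k(\mathcal U/\mathcal V)=0$ for $k\ge1$. The Koszul complex then shows that $f'_*\mathcal O_{M'}\to f_*\mathcal O_M$ is surjective. Its source is a quotient of $\mathcal O$, which proves (2). ∎

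## 6. Proofs of Theorems C and D

**Theorem 6.1.** $R\mu_*\mathcal O_Z=\mathcal O_Y$.

*Proof.* By Corollary 5.2 and Proposition 5.3(1), the cone of $f_*\mathcal O_M\to R\mu_*\mathcal O_Z$ lies in $D^{\le-1}$. So $R\mu_*\mathcal O_Z$ is a sheaf, and it is a quotient of $f_*\mathcal O_M$. By Proposition 5.3(2), it is a quotient of $\mathcal O_{\mathcal B}$. Since $Z$ is reduced and has image $Y$, this quotient is $\mathcal O_Y$. ∎

*Proof of Theorem C.* Kovács's criterion [KK, Theorem 1.6] states that if $\mu:Z\to Y$ is proper, $Z$ is Du Bois, and $\mathcal O_Y\to R\mu_*\mathcal O_Z$ splits, then $Y$ is Du Bois. It applies by Proposition 4.1 and Theorem 6.1.

To compute the class, put $\mathcal L_i=F_i/F_{i-1}$, and define operators on $K(\mathcal B)$ by
$$\Theta_t=\begin{cases}1&\text{if $t$ is fixed},\\ D_{t-1}\cdots D_{p_t}&\text{if $t$ is radical or an opener},\\ \prod_{j=k_t+1}^{t-1}\big(1-[\mathcal L_{k_t+1}\otimes\mathcal L_j]\big)&\text{if $t$ is a closer}.\end{cases}$$
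The space $N_t$ carries a complete flag, formed by the $R_i$ with $i\le t$ and the $N_t^s$. So the bundle $\mathrm{Fl}(V_t)$ over $Z_t$ maps to $\mathcal B$. Let $\xi_t$ be the pushforward of the class of its structure sheaf.

The description of $Z_{t-1}\to Z_t$ in Proposition 4.1 gives $\xi_{t-1}=\Theta_t\xi_t$. For a closer, this is the Koszul formula for the regular section $q(\ell,U)$. For a radical position or an opener, the choice of the $N^s_{t-1}$ contributes $D_{k_t-1}\cdots D_{p_t}$, and the choice of $F_{t-1}$ contributes $D_{t-1}\cdots D_{k_t}$. Hence
$$[\mathcal O_Y]=\Theta_1\Theta_2\cdots\Theta_n\,[\nu_*\mathcal O_{\widetilde Y_0}]. \tag{6.1}$$
Here $Y_0$ is the orbit closure from the proof of Proposition 5.3. The class on the right is given by Theorem B, and it equals $1$ in type AI. ∎

*Proof of Theorem D.* (2) Specialize (6.1) to type AI. With $x_i=1-[\mathcal L_i]$ and $\beta=-1$, the functor $D_i$ acts as $\partial_i^\beta$. Both sides of the asserted formula represent $[\mathcal O_{Y_z}]$ in $K(\mathrm{Fl}_N)$ for every $N\ge n$ [MP1], so they are equal. Homogeneity restores $\beta$.

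(1) First let $z$ be an involution, with rank function $r_{ij}$. In Corollary 5.2, the terms with $k=1$ are
$$\Lambda^{r_{ij}+1}F_i\otimes P'(F_1,\dots,F_j),\qquad j=b_s-1.$$
The stack $\mathcal C_0$ is the quotient of an affine space by a reductive group, so these bundles are projective objects. Therefore the kernel of $\mathcal O\to\mathcal H^0(\mathcal K)$ is generated by the images of equivariant maps from these bundles to $\mathcal O$.

By the first fundamental theorem for $\prod GL(F_i)$, any such map is a linear combination of complete contractions. A contraction sends every vector to $F_n$ and pairs the vectors using $q$. After antisymmetrizing $r_{ij}+1$ vectors from $F_i$, it becomes either zero or a multiple of an $(r_{ij}+1)$-minor of $q:F_i\to F_j^*$.

By Theorem 6.1, the ideal sheaf of $Y_z$ is thus contained in the ideal generated by these minors. The reverse inclusion is clear.

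Now complete $w$ to an involution $z\in S_{2n}$ by matching its zero rows, in order, with $n+1,n+2,\dots$. Consider the smooth surjection from $GL_{2n}$ to the symmetric $n\times n$ matrices that sends $g$ to the upper left block of $g^Tg$. By Fulton's essential set lemma [Fu], the ideal of minors for $w$ pulls back to the ideal of minors for $z$. We have just shown that the latter is radical, so the former is radical too. Its zero set is the closure of an orbit of a connected Borel subgroup, so the ideal is prime. ∎

**Remark 6.2.** Theorem C fails for the split pair of type $G_2$. Let $\alpha$ be the long simple root and $\alpha'$ the short one. The complement of the open orbit is cut out by invariant sections $f_\alpha$ and $f_{\alpha'}$ of weights $2\omega_\alpha$ and $2\omega_{\alpha'}$. Along the fibres of $\pi_{s_\alpha}$, the section $f_\alpha$ is a quadratic form. Its discriminant is invariant of weight $2(2\omega_\alpha-\alpha)=6\omega_{\alpha'}$, so by sphericity it is a scalar multiple of $f_{\alpha'}^3$. Hence the divisor $f_\alpha=0$ has cusps in codimension one, and is not seminormal.
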